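\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label={\arabic*.}}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\F{\mathbf{F}}
\def\P{\mathbf{P}}
\def\E{\mathbf{E}}
\def\Ball{\mathcal{B}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\coll}{coll}

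\begin{document}
\baselineskip=13pt

\title[Rapid random two-generation of classical groups]{Rapid random two-generation of classical groups over small fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for fixed $q$, two random elements of a classical group $G$ of large dimension $n$ over $\F_q$ generate it with diameter of order $\log|G|$. More precisely, for every $\delta>0$ there is a $C$ such that the diameter is at most $q^Cn^2$ with probability at least $1-\delta$ whenever $n\geq q^C$. This gives Babai's conjecture, with the optimal exponent, for random pairs in classical groups over small fields.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Random two-generation}

A large finite simple group is generated by almost all pairs of its elements. This is due to Dixon \cite{Dix} for the alternating groups, and to Kantor and Lubotzky \cite{KL} and Liebeck and Shalev \cite{LS} for the groups of Lie type. Jezernik and Zozaya \cite{JZ} recently proved the corresponding statement for the Lie algebras $\mathfrak{sl}_n(\F_q)$, outside two exceptional families. Their main difficulty is the case of a fixed field and growing dimension, in which a generic property need not hold at a typical rational point.

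\subsection{Rapid two-generation}

The next question is how quickly a random pair generates. Let $\Ball_R(A,B)$ be the set of values of words of length at most $R$ in $A^{\pm1},B^{\pm1}\in G$, and let $\diam(G;A,B)$ be the least $R$ with $\Ball_R(A,B)=G$. Counting words shows that this is at least of order $\log|G|$. Babai's conjecture \cite{BS} predicts the upper bound $(\log|G|)^{O(1)}$ for all generating sets of nonabelian finite simple groups. Its restriction to random generators is a well-known problem in its own right, see \cite[Problem 10.8.6]{Lub} and \cite{EJ}.

In bounded rank, a random pair has diameter $O(\log|G|)$ by Breuillard, Green, Guralnick and Tao \cite{BGGT}. Barbieri, Jezernik and Mi\v{s}\v{c}i\v{c} \cite{BJM} proved an analogue for split Lie algebras of fixed type. In the alternating group of degree $n$, a polynomial bound for random pairs was found by Babai and Hayes \cite{BH} and lowered to $n^2(\log n)^{O(1)}$ by Helfgott, Seress and Zuk \cite{HSZ}.

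For classical groups of large dimension $n$, the closest earlier results need more than two generators. Eberhard and Jezernik \cite{EJ} obtained diameter $q^2n^{O(1)}$ with $q^{O(1)}$ random generators, and $n^{O(\log p)}$ with three random generators of $\SL_n(p)$ for small primes $p$. Eberhard \cite{Ebe} extended the second result to linear, unitary and symplectic groups over small fields. For a random pair, even in $\SL_n(2)$, we know of no published bound better than $q^{O(n\log^2n)}$, which holds for all generating sets \cite{HMPQ}. The introduction of \cite{EJ} also records that there is no consensus on whether a logarithmic bound should be expected in unbounded rank.

\subsection{Main result}

By a \emph{classical group} we mean one of $\SL(V)$, $\SU(V)$, $\Sp(V)$, $\Omega(V)$, where $V=\F_q^n$. In the unitary case $q$ is a square, and in the orthogonal case $q$ is odd if $n$ is odd.

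\begin{theorem}\label{thm:main}
For every $\delta>0$ there is a constant $C$ such that the following holds. Let $G$ be a classical group on $\F_q^n$ with $n\geq q^C$, and let $A,B\in G$ be independent and uniformly random. Then, with probability at least $1-\delta$, the elements $A,B$ generate $G$ and
\[
\diam(G;A,B)\leq q^Cn^2.
\]
\end{theorem}

The bound passes to the simple quotient of $G$, and $\log|G|$ has order $n^2\log q$. Letting $\delta$ tend to $0$ slowly, we obtain the following.

\begin{corollary}\label{cor:main}
Let $G$ be a finite simple classical group of dimension $n\to\infty$ over $\F_q$, and let $A,B\in G$ be uniformly random.
\begin{enumerate}
\item If $q$ is fixed, then $\diam(G;A,B)/\log|G|$ is bounded in probability.
\item If $q=n^{o(1)}$, then $\diam(G;A,B)=(\log|G|)^{1+o(1)}$ with probability $1-o(1)$.
\end{enumerate}
\end{corollary}

Both the number of generators and, for fixed $q$, the order of the bound are best possible. The constant in Theorem~\ref{thm:main} does depend on $\delta$. We do not treat fields whose size is a fixed power of $n$ or larger, and we do not prove a uniform spectral gap.

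\subsection{Method of proof}

The arguments in \cite{EJ,Ebe} first search for a short word of minimal support and then take its conjugates. We instead insert such elements into the generator $B$, which does not change its distribution, and compare the values of one word before and after the insertion.

As in \cite{JZ}, the starting point is an irreducible factor of the characteristic polynomial of $A$. Here we want its degree to be bounded. Then a bounded power $a$ of $A$ fixes a subspace pointwise, and so commutes with root elements $c_1,\dots,c_k$ supported on it. Replacing $B$ by $c_iB$ changes neither the law of $B$ nor the two elements $a$ and $B^{-1}aB$. This substitution is a finite version of Goldman's twist flow \cite{Gol}.

Now consider a word $w=u_1Bu_2B\cdots u_mB$, where the $u_s$ are words in $a$ and $B^{-1}aB$. The quotient $w(A,c_iB)\,w(A,B)^{-1}$ is a product of $m$ conjugates of $c_i$, and the $u_s$ decide which conjugates appear. We show that words $u_s$ of length $O(n)$ offer almost the full range of choices. With $m=O(n)$, the $k$ quotients then take at least $|G|^{k-1}$ joint values. They are determined by $k+1$ elements, taken from $k+1$ identically distributed balls of radius $O(n^2)$. So a typical ball has size at least $|G|^{1-O(1/k)}$.

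It remains to pass from such a ball to the whole group in boundedly many multiplications. A Fourier argument in a Heisenberg subgroup yields a full unipotent block. Since short words move every vector to an almost uniform position, conjugates of this block produce an entire conjugacy class of size $|G|^{\Omega(1)}$, and a bounded power of this class is $G$.

\subsection{Reader's guide}

Section~\ref{sec:groups} fixes a common language for the four families and states the character bounds we use. Section~\ref{sec:A} records the required properties of $A$. Section~\ref{sec:words} studies how words in $a$ and $B^{-1}aB$ move vectors. Section~\ref{sec:ball} contains the comparison argument that gives a large ball. Section~\ref{sec:block} finds a unipotent block inside a bounded power of this ball. Section~\ref{sec:everything} spreads the block to the whole group and completes the proof.

\section{Classical groups}\label{sec:groups}

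Throughout, $G$ is a classical group on $V=\F_q^n$ and $n$ is large. In particular $G$ is quasisimple and $q^{n^2/3}\leq|G|\leq q^{n^2}$. For Witt's theorem and other standard facts we refer to \cite{Tay}.

\subsection{Vectors and forms}

If $G\neq\SL(V)$, let $M=V$ with its defining form. In the linear case, let $M=V\oplus V^*$, with the symmetric form for which both summands are totally isotropic and $(v,\phi)=\phi(v)$. In this case a \emph{vector} means an element of $V$ or of $V^*$, subspaces are spanned by vectors, and linear maps respect the two summands. For $X$ inside one summand, $X^\perp$ is its annihilator in the other.

In all cases $M$ carries a nondegenerate $G$-invariant form, linear in the first variable, with $(y,x)=\varepsilon\overline{(x,y)}$. Here $\varepsilon=-1$ in the symplectic case and $\varepsilon=1$ otherwise, and the bar is trivial except in the unitary case. A subspace is \emph{totally singular} if the form vanishes on it, together with the quadratic form in the orthogonal case.

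\subsection{Root elements}

Let $\bx,\by$ be $\ell$-tuples of vectors that together span a totally singular subspace. In the linear case, one of them is required to lie in $V$ and the other in $V^*$. Define
\[
T_{\bx,\by}(v)=\sum_{i=1}^\ell\bigl((v,y_i)x_i-\varepsilon(v,x_i)y_i\bigr),
\qquad
\tau(\bx,\by)=1+T_{\bx,\by}.
\]
Then $\tau(\bx,\by)\in G$. For $\ell=1$ and independent $x,y$, this is a transvection of $V$ in the linear case and a Siegel transformation otherwise. We have
\[
g\,\tau(\bx,\by)\,g^{-1}=\tau(g\bx,g\by),\qquad \tau(\bx,\by)=\tau(-\varepsilon\by,\bx),
\]
and $\tau(\bx+\bx',\by)=\tau(\bx,\by)\tau(\bx',\by)$ if $\langle\bx,\bx',\by\rangle$ is totally singular. We write $[g,h]=ghg^{-1}h^{-1}$.

\begin{lemma}\label{lem:commutator}
Let $\bx,\by$ be as above. Let $\be,\bff$ be $\ell$-tuples orthogonal to $\bx$ and $\by$, each spanning a totally singular subspace, with $(f_i,e_l)=\delta_{il}$. In the linear case, assume that $\bff$ lies in the same summand as $\bx$. Then
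\[
\tau(\bx,\by)=[\tau(\bx,\be),\tau(\bff,\by)].
\]
\end{lemma}
\begin{proof}
The element $\tau(\bx,\be)$ fixes $\by$ and sends $\bff$ to $\bff+\bx$. It therefore conjugates $\tau(\bff,\by)$ to $\tau(\bx,\by)\tau(\bff,\by)$.
\end{proof}

\subsection{Orbits}

The following estimate is standard, see \cite{EJ} and \cite[Section 2]{LT} for similar versions.

\begin{lemma}\label{lem:orbit}
Let $U$ be a subspace, and let $v_1,\dots,v_f$ be vectors independent modulo $U$, where $\dim U+f\leq D\leq n/10$. Then the orbit of $(v_1,\dots,v_f)$ under the pointwise stabiliser of $U$ in $G$ has at least $q^{f(n-D-4)}$ elements.
\end{lemma}
\begin{proof}
By induction it is enough to treat a single vector $v\notin U$. In the linear case, say $v\in V$, and choose $\phi\in V^*$ vanishing on $U\cap V$ with $\phi(v)=1$. For every $x\in V$ orthogonal to $\phi$ and $U$, the element $\tau(x,\phi)$ fixes $U$ pointwise and sends $v$ to $v+x$.

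In the other cases, choose a hyperbolic pair $e,e'$ orthogonal to $U+\langle v\rangle$. For every $z\in(U+\langle e,e'\rangle)^\perp$ there is a scalar $\alpha$ such that $v'=v+z+e+\alpha e'$ has the same norm as $v$. Also $v'-v\in U^\perp$, and $v'\notin U$ because $(v',e')\neq0$. By Witt's theorem, some isometry fixes $U$ pointwise and sends $v$ to $v'$. This gives at least $q^{n-D-2}$ images under the isometry group, in which $G$ has index at most $q^2$.
\end{proof}

We will reveal a uniformly random $B\in G$ by asking for its values, or those of $B^{-1}$, on successive vectors. At any time $B$ is known on some subspace $U$ and $B^{-1}$ on $BU$, and conditionally $B$ is uniform on a coset of the pointwise stabiliser of $U$. If we next ask about $f$ vectors that are independent modulo the relevant known domain, then each answer has probability at most $q^{-f(n-D-4)}$.

\subsection{Products of conjugates}

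Our main external input is the following bound of Larsen and Tiep.

\begin{theorem}[{\cite[Theorem A]{LT}}]\label{thm:LT}
There is an absolute constant $c>0$ such that $|\chi(g)|\leq\chi(1)^{1-c\log|g^G|/\log|G|}$ for every finite quasisimple group $G$ of Lie type, every irreducible character $\chi$ of $G$, and every $g\in G$.
\end{theorem}

We also use that, for large $n$, a classical group has at most $28q^n$ conjugacy classes \cite[Theorem 1.1]{FG}, and that its nontrivial irreducible characters have degree at least $q^{n/4}$ \cite{LaS}.

\begin{lemma}\label{lem:class}
There is an absolute integer $C_0\geq1$ such that the following holds. Let $1\leq\ell\leq n/200$, and let $z=\tau(\bx,\by)$, where the $2\ell$ entries of $\bx,\by$ are independent. Then $z$ determines $(\bx,\by)$ up to $q^{4\ell^2}$ choices, and $|z^G|\leq q^{2\ell n}$. If $m\geq C_0n/\ell$, then a product of $m$ independent uniformly random conjugates of $z$ equals any given element of $G$ with probability between $1/(2|G|)$ and $3/(2|G|)$.
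\end{lemma}
\begin{proof}
The first claim holds because $(z-1)M=\langle\bx,\by\rangle$, and the second because there are at most $q^{2\ell n}$ pairs of tuples. By Lemma~\ref{lem:orbit},
\[
|z^G|\geq q^{2\ell(n-2\ell-4)-4\ell^2}\geq q^{\ell n}\geq|G|^{\ell/n}.
\]
Take $C_0\geq10/c$. By the Frobenius formula and Theorem~\ref{thm:LT}, the probability in question, multiplied by $|G|$, differs from $1$ by at most
\[
\sum_{\chi\neq1}\chi(1)^2\left|\frac{\chi(z)}{\chi(1)}\right|^m\leq\sum_{\chi\neq1}\chi(1)^{-8}\leq28q^{-n}\leq\frac12.\qedhere
\]
\end{proof}

\section{The first generator}\label{sec:A}

In this section $A\in G$ is uniformly random. We show that $A$ has no large eigenspaces, but does have an invariant subspace of bounded dimension.

\subsection{Eigenspaces}

Eigenspaces are always taken in $V\otimes\overline{\F}_q$. Their dimensions on $V^*$ are the same.

\begin{lemma}\label{lem:eigenspaces}
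For $1\leq e\leq n/10$, the expected number of nonzero vectors $v$ for which $v,Av,\dots,A^ev$ are dependent is at most $q^{2e+6}$. With probability $1-o(1)$, all eigenspaces of $A$ have dimension at most $2\sqrt n$.
\end{lemma}
\begin{proof}
Fix $v$ and reveal $Av,A^2v,\dots$ in turn. By Lemma~\ref{lem:orbit}, the first dependence occurs at $A^iv$ with probability at most $q^iq^{-(n-i-4)}$. Summing over $i\leq e$ and over fewer than $2q^n$ vectors proves the first claim.

An eigenvalue whose eigenspace has dimension above $2\sqrt n$ has degree at most $\sqrt n/2$ over $\F_q$. The kernel of its minimal polynomial evaluated at $A$ then contains at least $q^{2\sqrt n}-1$ of the vectors counted above, with $e=\lfloor\sqrt n/2\rfloor$. Now apply Markov's inequality.
\end{proof}

\subsection{An irreducible factor of bounded degree}

\begin{lemma}\label{lem:factor}
For all $K\geq1$ and $\delta>0$ there is a $d$ such that, if $n$ is large in terms of $d$, then with probability at least $1-\delta/2$ the element $A$ acts irreducibly on an invariant totally singular subspace $E\leq V$ with $K\leq\dim E\leq d$.
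\end{lemma}
\begin{proof}
For a monic polynomial $f$ of degree $e$ with $f(0)\neq0$, put $f^*(x)=x^e\bar f(1/x)/\bar f(0)$. At most $q^{e/2+1}$ of these polynomials satisfy $f=f^*$. Hence, for $e$ at least an absolute constant $e_0$, there is a set $\mathcal F_e$ of at least $q^e/(4e)$ monic irreducibles of degree $e$ that is disjoint from $\mathcal F_e^*$. Let $\mathcal F$ be the union of the $\mathcal F_e$ over $\max(K,e_0)\leq e\leq d$. Let $X$ count the $A$-invariant totally singular subspaces of $V$ on which the characteristic polynomial of $A$ belongs to $\mathcal F$.

By Witt's theorem, $G$ is transitive on independent totally singular tuples in $V$ of any given length up to $2d$. So it is transitive on totally singular subspaces of dimension $e$, and a stabiliser induces all of $\GL_e(q)$. A random element of $\GL_e(q)$ has a given irreducible characteristic polynomial with probability $1/(q^e-1)$. Therefore
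\[
\E X=\sum_{f\in\mathcal F}\frac1{q^{\deg f}-1}\geq\sum_{e=\max(K,e_0)}^d\frac1{4e}.
\]
Two distinct subspaces $E,E'$ counted by $X$ meet trivially. They are also orthogonal, since $\mathcal F\cap\mathcal F^*=\emptyset$. Thus $E\oplus E'$ is totally singular, and the same computation with $\GL(E)\times\GL(E')$ gives $\E X(X-1)=(\E X)^2$. Chebyshev's inequality now yields $\P(X=0)\leq1/\E X$, which is at most $\delta/2$ for large $d$.
\end{proof}

\subsection{Good elements}

For the rest of the paper fix $0<\delta<1$, put
\[
\eta=\frac1{1000C_0},\qquad k=\lceil10^5/\delta\rceil,\qquad K=2k,
\]
and take $d$ from Lemma~\ref{lem:factor}. We assume $n\geq q^C$, where $C$ is sufficiently large in terms of $\delta$. All terms $o(1)$ tend to $0$ as $n\to\infty$, uniformly in $q$.

Call a nonzero vector $v$ \emph{exceptional} if $v,Av,\dots,A^{K-1}v$ are dependent. Call $A$ \emph{good} if its eigenspaces have dimension at most $2\sqrt n$, there are at most $q^{\eta n/2}$ exceptional vectors, and there is a subspace $E$ as in Lemma~\ref{lem:factor}. By the last two lemmas, $A$ is good with probability at least $1-\delta/2-o(1)$.

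For each good $A$, fix such an $E$ and set
\[
a=A^{q^{\dim E}-1}.
\]
Then $a$ fixes $E$ pointwise. We can therefore choose a tuple
\[
\omega=(x_1,y_1,\dots,x_k,y_k)
\]
of independent vectors that are fixed by $a$ and span a totally singular subspace. Outside the linear case, take them in $E$. In the linear case, take the $x_i$ in $E$. The fixed space of $a$ on $V^*$ has dimension at least $2k$, so it contains $k$ independent vectors $y_i$ orthogonal to $x_1,\dots,x_k$. In all cases, the elements
\[
c_i=\tau(x_i,y_i)\qquad(1\leq i\leq k)
\]
depend only on $A$ and commute with $a$.

\section{Words acting on vectors}\label{sec:words}

We now fix a good $A$ and let $B\in G$ be uniformly random. The aim of this section is to show that words in $a$ and $B^{-1}aB$ send a bounded tuple of vectors to almost as many places as the whole group does.

\subsection{Trajectories}

We follow a tuple through a word and reveal $B$ along the way. This method goes back to \cite{BrS,FJRST} and was developed for classical groups in \cite{EJ}. The version below allows constants between the letters, and the letters need not form a reduced word.

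\begin{proposition}\label{prop:trajectory}
Let $g_1,\dots,g_L\in G$ have all eigenspaces of dimension at most $\sigma$, and let $\epsilon_1,\dots,\epsilon_L\in\{\pm1\}$. Let $\bv,\bz$ be $\kappa$-tuples of vectors, where $\bv$ is independent and $\kappa L\leq n/10$. Then
\[
\P\bigl(g_LB^{\epsilon_L}\cdots g_1B^{\epsilon_1}\bv=\bz\bigr)\leq q^{-\kappa(n-\sigma)+11\kappa^3L}.
\]
\end{proposition}
\begin{proof}
View $\bv$ as an injective linear map $v_0\colon F\to M$, where $F=\F_q^\kappa$. In the linear case $F$ is split into two summands accordingly, so that in all cases $\dim\Hom(R,M)=n\dim R$ for $R\leq F$. Put $w_t=B^{\epsilon_t}v_{t-1}$ and $v_t=g_tw_t$. Let $Y_0=0$, and for $t\geq1$ let $Y_t$ be spanned by $\bz$ and the images of $v_0,\dots,v_{t-1},w_1,\dots,w_t$. Once $w_1,\dots,w_t$ have been revealed, the known domains of both $B$ and $B^{-1}$ lie in $Y_t$. Define
\[
Z_t=\{x\in F\mid v_t(x)\in Y_t\}.
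\]
We have $Z_0=0$, while $Z_L=F$ on the event in question. We claim that for $r\geq1$,
\begin{equation}\label{eq:increment}
\P\bigl(\dim Z_{t+1}\geq\dim Z_t+r\mid w_1,\dots,w_t\bigr)\leq q^{-r(n-\sigma)+10\kappa^2L}.
\end{equation}

Choose a complement $F'$ of $Z_t$ in $F$, of dimension $f$. First reveal $w_{t+1}$ on $Z_t$. Since $v_t(Z_t)\leq Y_t$, the known domain of $B^{\epsilon_{t+1}}$ still lies in $Y_t$. The map $v_t|_{F'}$ is injective modulo $Y_t$. So by Lemma~\ref{lem:orbit}, the map $w=w_{t+1}|_{F'}$ takes each value with conditional probability at most $q^{-f(n-\kappa L-4)}$. Moreover $Y_{t+1}=Y'+w(F')$, where $Y'$ is already known and has dimension at most $3\kappa L$.

Suppose that $\dim Z_{t+1}\geq\dim Z_t+r$. Then $F'\cap Z_{t+1}$ contains an $r$-dimensional subspace $R$, and there are linear maps $\beta\colon R\to F'$ and $\gamma\colon R\to Y'$ with
\[
g_{t+1}w|_R-w\beta=\gamma.
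\]
There are at most $q^{2\kappa^2+3\kappa^2L}$ choices of $(R,\beta,\gamma)$. For each of them, the left side is a linear function of $w\in\Hom(F',M)$ of rank at least $r(n-\sigma)$. To see this, restrict to those $w$ that factor through a projection $\pi\colon F'\to R$, and triangularise $\pi\beta$ over $\overline{\F}_q$. The function becomes block triangular, with $r$ diagonal blocks of the form $g_{t+1}-\lambda$. Hence each choice accounts for at most $q^{fn-r(n-\sigma)}$ values of $w$, and \eqref{eq:increment} follows.

If $Z_L=F$, there are integers $r_1,\dots,r_L\geq0$ with sum $\kappa$ such that $\dim Z_t\geq\dim Z_{t-1}+r_t$ whenever $r_t>0$. There are at most $L^\kappa\leq q^{\kappa L}$ such sequences. By \eqref{eq:increment}, each occurs with probability at most $q^{-\kappa(n-\sigma)+10\kappa^3L}$.
\end{proof}

\subsection{A family of words}

Put
\[
b=B^{-1}aB,\qquad r=\left\lfloor\frac{\eta n}{200K^3}\right\rfloor,\qquad N=q^{\lceil400K^4/\eta\rceil},
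\]
so that $N^r\geq q^{Kn}$. Consider the words
\begin{equation}\label{eq:words}
u=a^{i_r}b\,a^{i_{r-1}}b\cdots a^{i_1}b\qquad(1\leq i_1,\dots,i_r\leq N).
\end{equation}
They have length $q^{O_\delta(1)}n$ in $A$ and $B$. For a tuple $\bv$, let $\coll(\bv)$ be the probability that $u\bv=u'\bv$, where $u,u'$ are independent uniformly random words of this form. This quantity depends on $B$ only through $b$.

\begin{proposition}\label{prop:collision}
For every fixed independent tuple $\bv$ of $\kappa\leq K$ vectors,
\[
\E_B\coll(\bv)\leq q^{-\kappa n+\eta n}.
\]
\end{proposition}
\begin{proof}
The polynomial $x^l-\mu$ is a product of $l$ linear factors. So the eigenspaces of $A^{\pm l}$ have dimension at most $2l\sqrt n$. In particular, for $0<|i|\leq N$ those of $a^i$ have dimension at most $\sigma=2q^dN\sqrt n$. Since $n\geq q^C$, we have $K\sigma\leq\eta n/4$.

The exponent sequences of $u$ and $u'$ agree with probability $N^{-r}\leq q^{-Kn}$. Otherwise, let $t$ be the largest index at which they differ. Then
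\[
au^{-1}u'=a\,b^{-1}a^{-i_1}\cdots b^{-1}a^{i_t'-i_t}b\cdots a^{i_1'}b.
\]
After substituting for $b$, this is a word as in Proposition~\ref{prop:trajectory} with $L\leq4r$, all of whose constants are powers $a^i$ with $0<|i|\leq N$. Taking $\bz=a\bv$ gives $\P_B(u\bv=u'\bv)\leq q^{-\kappa n+\eta n/2}$.
\end{proof}

\subsection{Spreading every vector}

Call a probability measure $\nu$ on $G$ \emph{spreading} if
\[
\nu\{g\mid gv=v'\}\leq q^{-0.98n}
\]
for all nonzero vectors $v,v'$. The previous proposition concerns one tuple at a time, and we now turn it into this statement about all vectors at once.

\begin{proposition}\label{prop:spreading}
With probability $1-o(1)$, the ball $\Ball_R(A,B)$ of some radius $R=q^{O_\delta(1)}n^2$ supports a spreading measure.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:collision}, Markov's inequality and a union bound, the following hold with probability $1-o(1)$:
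\begin{align*}
\coll(v)&\leq q^{-n+2\eta n}&&\text{for all exceptional }v,\\
\coll(v,Av,\dots,A^{K-1}v)&\leq q^{-Kn+3n}&&\text{for all other }v\neq0.
\end{align*}
Fix such a $B$, and let $u$ be a random word \eqref{eq:words}. Put $\theta=q^{-0.99n}$. For $v\neq0$ and $0\leq i<K$, let $H_i$ be the set of values that $uA^iv$ takes with probability above $\theta$. Then $|H_i|\leq1/\theta$. If $v$ is not exceptional, the Cauchy--Schwarz inequality gives
\[
\P(uA^iv\in H_i\text{ for all }i)\leq\bigl(\theta^{-K}q^{-Kn+3n}\bigr)^{1/2}\leq1/2,
\]
because $K\geq400$. If $v$ is exceptional, then in the same way $\P(uv\in H_0)\leq1/2$. In both cases, $\P(uA^iv\notin H_i)\geq1/(2K)$ for some $i$.

Let $\mu$ be the law of $uA^i$, with $i$ uniform in $\{0,\dots,K-1\}$ and independent of $u$. Write $p_t(v,v')=\mu^{*t}\{g\mid gv=v'\}$, and let $m_t$ be the maximum of $p_t$ over nonzero vectors. We have shown that $p_1(v,\cdot)$ dominates a measure of mass at least $\gamma=1/(2K^2)$ whose atoms are at most $\theta$. Since $\sum_yp_t(y,v')=1$, it follows that
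\[
p_{t+1}(v,v')=\sum_yp_1(v,y)p_t(y,v')\leq\theta+(1-\gamma)m_t.
\]
Hence $m_t\leq\theta/\gamma+(1-\gamma)^t$, and $\mu^{*t}$ is spreading for $t=\lceil2K^2n\log q\rceil$.
\end{proof}

\section{Obtaining a large ball}\label{sec:ball}

We keep a good $A$ fixed and compare the pair $(A,B)$ with its twists. Put
\[
B_0=B,\qquad B_i=c_iB\quad(1\leq i\leq k).
\]
Each $B_i$ is uniformly random in $G$. Since $c_i$ commutes with $a$, we have $B_i^{-1}aB_i=b$ for all $i$. Thus every word \eqref{eq:words} takes the same value on all the pairs $(A,B_i)$.

\subsection{Comparing the twists}

The next estimate is deterministic.

\begin{proposition}\label{prop:twist}
Suppose that $\coll(\omega)\leq q^{-2kn+2\eta n}$. Then for some $R=q^{O_\delta(1)}n^2$ not depending on $B$,
\[
\prod_{i=0}^k|\Ball_R(A,B_i)|\geq|G|^{k-1}.
\]
\end{proposition}
\begin{proof}
By the Cauchy--Schwarz inequality, $u\omega$ takes at least $q^{2kn-2\eta n}$ values as $u$ runs over the words \eqref{eq:words}. By Lemma~\ref{lem:class}, the tuple $(uc_iu^{-1})_{i\leq k}$ determines $u\omega$ up to $q^{4k}$ choices. So there is a set $\mathcal U$ of at least $q^{2kn-3\eta n}$ words for which these tuples of conjugates are pairwise distinct.

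Let $m=C_0n$. For $(u_1,\dots,u_m)\in\mathcal U^m$ and $0\leq i\leq k$, put
\[
w_i=u_1B_iu_2B_i\cdots u_mB_i.
\]
Then $w_i\in\Ball_R(A,B_i)$ with $R=q^{O_\delta(1)}n^2$. Write $h_s=u_1Bu_2\cdots Bu_s$. Moving all occurrences of $c_i$ to the left, we obtain
\[
w_iw_0^{-1}=(h_1c_ih_1^{-1})(h_2c_ih_2^{-1})\cdots(h_mc_ih_m^{-1})\qquad(1\leq i\leq k).
\]

The $k\times m$ array $(h_sc_ih_s^{-1})$ determines $(u_1,\dots,u_m)$. Indeed, once $u_1,\dots,u_{s-1}$ are known, its $s$-th column determines $(uc_iu^{-1})_{i\leq k}$ for $u=u_s$, and hence $u_s$. We thus obtain $|\mathcal U|^m$ distinct arrays.

On the other hand, by Lemma~\ref{lem:class}, at most $3q^{2nm}/(2|G|)$ sequences of $m$ conjugates of $c_i$ have any given product. The number of distinct tuples $(w_iw_0^{-1})_{1\leq i\leq k}$ is therefore at least
\[
q^{(2kn-3\eta n)m}\left(\frac{2|G|}{3q^{2nm}}\right)^k=q^{-0.003n^2}\left(\frac{2|G|}3\right)^k\geq|G|^{k-1}.
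\]
Each such tuple is determined by $(w_0,\dots,w_k)$, and the claim follows.
\end{proof}

\subsection{A typical ball}

\begin{theorem}\label{thm:ball}
Let $A$ be good and let $B$ be uniformly random. For $R$ as above, with probability at least $1-\delta/10-o(1)$ we have
\[
|\Ball_R(A,B)|\geq|G|^{1-1/5000}.
\]
\end{theorem}
\begin{proof}
Let $\mathcal E$ be the event that the hypothesis of Proposition~\ref{prop:twist} holds. It has probability $1-o(1)$ by Proposition~\ref{prop:collision}. It depends only on $b$, so it is invariant under $B\mapsto c_iB$. Define $\Delta(B)\geq0$ by $|\Ball_R(A,B)|=|G|^{1-\Delta(B)}$. On $\mathcal E$ we have $\sum_{i=0}^k\Delta(B_i)\leq2$. The $k+1$ variables $\mathbf 1_{\mathcal E}\Delta(B_i)$ have the same distribution, whence
\[
\E\bigl(\mathbf 1_{\mathcal E}\Delta(B)\bigr)\leq2/k.
\]
By Markov's inequality, the probability that $\mathcal E$ holds and $\Delta(B)>1/5000$ is at most $10^4/k\leq\delta/10$.
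\end{proof}

\section{Obtaining a unipotent block}\label{sec:block}

Here we show that a bounded power of any sufficiently large subset of $G$ contains a large abelian unipotent subgroup. For $\SL_n(q)$, a Bogolyubov theorem in the same spirit was proved by Evra, Kindler and Lifshitz \cite{EKL}. We give a direct argument that covers all four families. It uses a maximal restriction followed by an inner product estimate, a combination familiar from \cite{GLMWZ}.

\subsection{Sums of products of matrices}

\begin{lemma}\label{lem:bilinear}
Let $E_1,E_2,E_3$ have dimension $h\geq3$ over $\F_q$. Let $\mathcal X\subseteq\Hom(E_2,E_1)$ and $\mathcal Y\subseteq\Hom(E_3,E_2)$ have density at least $q^{-h^2/100}$. Then there are subspaces $I\leq E_1$ and $P'\leq E_3$, with $\dim I\geq0.9h$ and $\dim P'\leq0.1h$, such that every element of $\Hom(E_3/P',I)$ is a sum of six products $XY$ with $X\in\mathcal X-\mathcal X$ and $Y\in\mathcal Y-\mathcal Y$.
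\end{lemma}
\begin{proof}
Consider subspaces $P\leq E_1^*$ and subsets $\mathcal X'\subseteq\mathcal X$ on which $\xi X$ is constant for each $\xi\in P$. Choose them so as to maximise $|\mathcal X'|q^{0.9h\dim P}$. Comparing with $P=0$ gives
\[
q^{h^2-0.1h\dim P}\geq|\mathcal X|\geq q^{0.99h^2},
\]
so $\dim P\leq0.1h$. Fix $X_0\in\mathcal X'$, and let $X$ be uniform in $\mathcal X'-X_0$. The image of $X$ lies in the annihilator $I$ of $P$. If $\xi_1,\dots,\xi_r$ are independent modulo $P$, then by maximality $(\xi_iX)_{i\leq r}$ takes each value with probability at most $q^{-0.9hr}$.

In the same way we find $P'\leq E_3$ of dimension at most $0.1h$ and a random $Y\in\mathcal Y-\mathcal Y$, independent of $X$, that vanishes on $P'$. For $v_1,\dots,v_r$ independent modulo $P'$, the tuple $(Yv_i)_{i\leq r}$ takes each value with probability at most $q^{-0.9hr}$.

Fix a nontrivial additive character $\psi$ of $\F_q$. Every nontrivial character of $\Hom(E_3/P',I)$ has the form $Z\mapsto\psi(\sum_{i\leq r}\xi_iZv_i)$, with $r\geq1$ and $\xi_i,v_i$ as above. There are at most $q^{2hr}$ characters for each $r$. By the Cauchy--Schwarz inequality and Parseval's identity on $\F_q^{hr}$,
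\[
\Bigl|\E\,\psi\Bigl(\sum_{i\leq r}(\xi_iX)(Yv_i)\Bigr)\Bigr|\leq q^{hr/2}q^{-0.45hr}q^{-0.45hr}=q^{-0.4hr}.
\]
As $\sum_{r\geq1}q^{2hr-2.4hr}<1$, Fourier inversion shows that a sum of six independent copies of $XY$ takes every value in $\Hom(E_3/P',I)$.
\end{proof}

\subsection{The block}

A \emph{block} is a pair of subspaces $I,J$, each of dimension at least $n/8$, whose sum is totally singular. In the linear case we require $I\leq V$ and $J\leq V^*$. A subset of $G$ \emph{contains} the block if it contains $\tau(\bx,\by)$ for all tuples $\bx$ in $I$ and $\by$ in $J$.

\begin{proposition}\label{prop:block}
Let $S\subseteq G$ be symmetric, with $|S|\geq|G|^{1-1/5000}$. Then $S^{96}$ contains a block.
\end{proposition}
\begin{proof}
Let $h=\lfloor n/7\rfloor$. Choose a totally singular subspace $W=E_1\oplus E_2\oplus E_3$ of $V$ with $\dim E_i=h$, and a totally singular subspace $W'\leq M$ in duality with $W$. The group $\SL(W)$ embeds in $G$, acting dually on $W'$ and trivially on the orthogonal complement of $W\oplus W'$. For $x\in W$ and $y\in W'$ with $(x,y)=0$, the transvection $v\mapsto v+(v,y)x$ corresponds to $\tau(x,y)$.

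For any subgroup $H\leq G$, some coset of $H$ contains at least $|H||S|/|G|$ elements of $S$. So $S^2\cap H$ has density at least $|G|^{-1/5000}\geq q^{-h^2/100}$ in $H$. Apply this to the subgroups $1+\Hom(E_2,E_1)$ and $1+\Hom(E_3,E_2)$ of $\SL(W)$, and apply Lemma~\ref{lem:bilinear} to the resulting sets. Since $[1+X,1+Y]=1+XY$, we find that $S^{96}$ contains $1+\Hom(E_3/P',I)$. This is the block formed by $I$ and
\[
J=\{y\in W'\mid y\perp E_1+E_2+P'\}.
\]
Both have dimension at least $0.9h\geq n/8$.
\end{proof}

\section{A block and a spreading measure give everything}\label{sec:everything}

We now combine a block with a spreading measure to cover $G$. One more hypothesis is needed for symplectic groups in even characteristic, because of their orthogonal subgroups. There, a \emph{compatible} quadratic form means one that polarises to the symplectic form.

\subsection{From a block to the group}

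\begin{theorem}\label{thm:cover}
There is an absolute constant $C_1$ such that the following holds. Let $S\subseteq G$ be a symmetric set containing $1,A,B$. Suppose that $S$ contains a block $I,J$ and supports a spreading measure $\nu$. If $G$ is symplectic and $q$ is even, suppose also that $A$ and $B$ have no common invariant compatible quadratic form. Then $S^{C_1}=G$.
\end{theorem}
\begin{proof}
Call an element \emph{short} if it lies in $S^{O(1)}$, with an absolute implied constant. All tuples in this proof have length $\ell=\lfloor n/200\rfloor$. The hypotheses are symmetric in $I$ and $J$, so Steps 1--4 also hold with these two interchanged.

\smallskip
\noindent\emph{Step 1: general position.}
Call $g\in G$ \emph{transverse} if the pairing between $gX$ and $Y$ has rank at least $n/20$ for all $X,Y\in\{I,J\}$, where $X\neq Y$ in the linear case. Let $h\in G$ be fixed and let $g$ have law $\nu$. If $hg$ is not transverse, then for some $X,Y$, a nonzero vector in a fixed $\lceil n/20\rceil$-dimensional subspace of $X$ is sent by $g$ into $h^{-1}Y^\perp$. This has probability at most
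\[
4q^{n/20+1}q^{7n/8}q^{-0.98n}=o(1).
\]

Next, let $J_0\leq J$ have dimension at most $\ell$, and let $g_1,\dots,g_{20}$ be independent with law $\nu$. We claim that with probability $1-o(1)$,
\begin{equation}\label{eq:span}
\sum_{s=1}^{20}\bigl(g_sI\cap J_0^\perp\bigr)=J_0^\perp.
\end{equation}
Otherwise some vector $\phi\notin J_0$ lies in $g_sI^\perp+J_0$ for every $s$. For given $\phi$ and $s$, this has probability at most $q^\ell q^{7n/8}q^{-0.98n}\leq q^{-n/10}$. A union bound over at most $q^n$ vectors $\phi$ proves the claim. In particular, \eqref{eq:span} holds for some transverse $g_1,\dots,g_{20}\in S$.

\smallskip
\noindent\emph{Step 2: mixing two conjugates of the block.}
Let $g\in S^2$ be transverse, let $\bj$ be a tuple in $J$, and let $\bd$ be a tuple in $gI\cap\bj^\perp$. We claim that $\tau(\bd,\bj)$ is short. The pairing between $I\cap\bd^\perp$ and $gJ\cap\bj^\perp$ has rank at least $n/20-2\ell\geq\ell$. Choose tuples $\bff$ in the first and $\be$ in the second with $(f_i,e_l)=\delta_{il}$. By Lemma~\ref{lem:commutator},
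\[
\tau(\bd,\bj)=[\tau(\bd,\be),\tau(\bff,\bj)].
\]
The first entry lies in $gSg^{-1}$ and the second in $S$.

\smallskip
\noindent\emph{Step 3: correction terms.}
Let $\bj$ be an independent tuple in $J$. For an $\ell\times\ell$ matrix $\Lambda$, define
\[
\zeta_\Lambda(v)=v+\sum_{i,l}\Lambda_{il}(v,j_l)j_i,
\]
so that $\zeta_\Lambda\zeta_{\Lambda'}=\zeta_{\Lambda+\Lambda'}$. For tuples $\bd,\bd'$ in $\bj^\perp$, a direct computation gives
\begin{equation}\label{eq:product}
T_{\bd,\bj}T_{\bd',\bj}=\zeta_\Pi-1,\qquad\Pi_{il}=-\varepsilon(d_l',d_i),
\end{equation}
and any product of three such maps vanishes. Suppose that $\bd_1,\dots,\bd_m$ are tuples in $\bj^\perp$, and that each of them and their sum $\bx$ spans a totally singular subspace. Then
\begin{equation}\label{eq:sum}
\tau(\bd_1,\bj)\cdots\tau(\bd_m,\bj)=\tau(\bx,\bj)\,\zeta_\Lambda,\qquad\Lambda_{il}=-\varepsilon\sum_{s<s'}(d_{s',l},d_{s,i}).
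\end{equation}
In the linear case $\Lambda=0$, and we put $J'=J$. In the other cases we will find a subspace $J'\leq J$ of codimension at most $60$ such that, when $\bj$ lies in $J'$, every $\zeta_\Lambda$ belonging to $G$ is short.

Take a transverse $g\in S$. The pairing between $I$ and $gI\cap\bj^\perp$ has rank at least $\ell$. So we can choose $\bd$ in the first and $\bd'$ in the second to realise any matrix $\Pi$ in \eqref{eq:product}. By Step 2,
\[
[\tau(\bd,\bj),\tau(\bd',\bj)]=\zeta_{\Pi-\varepsilon\bar\Pi^\top}
\]
is short. Now, if $\zeta_\Lambda\in G$, then $\Lambda+\varepsilon\bar\Lambda^\top=0$, and in the orthogonal case $\Lambda$ also has zero diagonal. Such a matrix has the form $\Pi-\varepsilon\bar\Pi^\top$, unless $G$ is symplectic, $q$ is even, and the diagonal of $\Lambda$ is nonzero. Outside that case we may take $J'=J$.

Suppose then that $G$ is symplectic and $q$ is even. By Step 1 with $J_0=0$, there are $g_1,\dots,g_{20}\in S$ with $\sum_sg_sI=V$ such that all of $g_s,Ag_s,Bg_s$ are transverse. List these elements as $h_1,\dots,h_{60}$. We claim that there are vectors $d_s\in h_sI$ with
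\[
\sum_sd_s=0,\qquad\vartheta=\sum_{s<s'}(d_s,d_{s'})\neq0.
\]
The expression $\vartheta$ is a quadratic form on the external direct sum of the $h_sI$, and its polar form is the pullback of the symplectic form under summation. If the claim fails, it descends to a compatible quadratic form $Q$ on $V$ that vanishes on every $h_sI$. Then $Q$, $Q\circ A$ and $Q\circ B$ are compatible forms vanishing on every $g_sI$. The difference of two compatible forms is additive and the $g_sI$ span $V$, so the three forms are equal. This contradicts the hypothesis.

Let $J'$ consist of the vectors of $J$ orthogonal to all $d_s$, and let $\bj$ lie in $J'$. Apply \eqref{eq:sum} to the tuples $\bd_s=(\lambda_1d_s,\dots,\lambda_\ell d_s)$, where the $\lambda_i$ are arbitrary scalars. Together with Step 2, it shows that $\zeta_\Lambda$ is short for $\Lambda_{il}=\vartheta\lambda_i\lambda_l$. These matrices realise every diagonal. Combining them with the alternating matrices already obtained gives all symmetric $\Lambda$.

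\smallskip
\noindent\emph{Step 4: one tuple is arbitrary.}
Let $\bj$ be an independent tuple in $J'$, and let $\bx$ be any tuple in $\bj^\perp$ that spans a totally singular subspace. By \eqref{eq:span} with $J_0=\langle\bj\rangle$, we can write $\bx=\bd_1+\dots+\bd_{20}$, where $\bd_s$ lies in $g_sI\cap\bj^\perp$ and $g_s\in S$ is transverse. The left side of \eqref{eq:sum} is short by Step 2. The factor $\zeta_\Lambda$ belongs to $G$, so it is short by Step 3. Hence $\tau(\bx,\bj)$ is short. Let $I'\leq I$ be the subspace that plays the role of $J'$ when $I$ and $J$ are interchanged.

\smallskip
\noindent\emph{Step 5: both tuples are arbitrary.}
Let $\bx,\by$ together span a totally singular subspace, with $\bx$ in $V$ and $\by$ in $V^*$ in the linear case. Take a transverse $g\in S$. After restricting to vectors orthogonal to $\bx$ and $\by$, the pairing between $gI'$ and $J'$ still has rank at least $n/20-120-4\ell\geq\ell$. So there are tuples $\bff$ in $gI'$ and $\be$ in $J'$ as in Lemma~\ref{lem:commutator}. By Step 4 and its symmetric version, both
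\[
\tau(\bx,\be)\qquad\text{and}\qquad\tau(\bff,\by)=g\,\tau(-\varepsilon g^{-1}\by,g^{-1}\bff)\,g^{-1}
\]
are short. Hence so is their commutator $\tau(\bx,\by)$.

The short elements therefore include a whole conjugacy class as in Lemma~\ref{lem:class}. By that lemma, every element of $G$ is a product of $\lceil C_0n/\ell\rceil=O(1)$ members of this class.
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The element $A$ is good with probability at least $1-\delta/2-o(1)$. Given a good $A$, apply Proposition~\ref{prop:spreading} and Theorem~\ref{thm:ball}. They provide a radius $R=q^{O_\delta(1)}n^2$ such that, with probability at least $1-\delta/10-o(1)$, the ball $\Ball_R(A,B)$ supports a spreading measure and has size at least $|G|^{1-1/5000}$. On this event, $S=\Ball_{96R}(A,B)$ contains a block by Proposition~\ref{prop:block}.

If $G$ is symplectic and $q$ is even, the compatible quadratic forms fall into two orbits, of sizes $q^{n/2}(q^{n/2}\pm1)/2$. The probability that $A$ and $B$ fix a common one is at most the sum of the reciprocals of these sizes, which is $o(1)$.

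Thus the hypotheses of Theorem~\ref{thm:cover} hold with probability at least $1-3\delta/5-o(1)$, and then $\diam(G;A,B)\leq96C_1R$. Since $n\geq q^C\geq2^C$, taking $C$ large in terms of $\delta$ makes the probability at least $1-\delta$ and the diameter at most $q^Cn^2$.
\end{proof}

\begin{thebibliography}{GLMWZ16}

\bibitem[BGGT15]{BGGT} E.~Breuillard, B.~Green, R.~Guralnick and T.~Tao, \emph{Expansion in finite simple groups of Lie type}, J. Eur. Math. Soc. 17 (2015).

\bibitem[BH05]{BH} L.~Babai and T.~P.~Hayes, \emph{Near-independence of permutations and an almost sure polynomial bound on the diameter of the symmetric group}, Proc. 16th ACM--SIAM SODA (2005).

\bibitem[BJM25]{BJM} M.~Barbieri, U.~Jezernik and M.~Mi\v{s}\v{c}i\v{c}, \emph{Diameter bounds for finite simple Lie algebras}, arXiv:2509.15351.

\bibitem[BrS87]{BrS} A.~Broder and E.~Shamir, \emph{On the second eigenvalue of random regular graphs}, Proc. 28th IEEE FOCS (1987).

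\bibitem[BS92]{BS} L.~Babai and \'A.~Seress, \emph{On the diameter of permutation groups}, European J. Combin. 13 (1992).

\bibitem[Dix69]{Dix} J.~D.~Dixon, \emph{The probability of generating the symmetric group}, Math. Z. 110 (1969).

\bibitem[Ebe23]{Ebe} S.~Eberhard, \emph{Diameter of classical groups generated by transvections}, arXiv:2308.07086.

\bibitem[EJ22]{EJ} S.~Eberhard and U.~Jezernik, \emph{Babai's conjecture for high-rank classical groups with random generators}, Invent. Math. 227 (2022).

\bibitem[EKL24]{EKL} S.~Evra, G.~Kindler and N.~Lifshitz, \emph{Polynomial Bogolyubov for special linear groups via tensor rank}, arXiv preprint (2024).

\bibitem[FG12]{FG} J.~Fulman and R.~Guralnick, \emph{Bounds on the number and sizes of conjugacy classes in finite Chevalley groups with applications to derangements}, Trans. Amer. Math. Soc. 364 (2012).

\bibitem[FJRST98]{FJRST} J.~Friedman, A.~Joux, Y.~Roichman, J.~Stern and J.-P.~Tillich, \emph{The action of a few permutations on $r$-tuples is quickly transitive}, Random Structures Algorithms 12 (1998).

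\bibitem[GLMWZ16]{GLMWZ} M.~G\"o\"os, S.~Lovett, R.~Meka, T.~Watson and D.~Zuckerman, \emph{Rectangles are nonnegative juntas}, SIAM J. Comput. 45 (2016).

\bibitem[Gol86]{Gol} W.~M.~Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986).

\bibitem[HMPQ19]{HMPQ} Z.~Halasi, A.~Mar\'oti, L.~Pyber and Y.~Qiao, \emph{An improved diameter bound for finite simple groups of Lie type}, Bull. Lond. Math. Soc. 51 (2019).

\bibitem[HSZ15]{HSZ} H.~A.~Helfgott, \'A.~Seress and A.~Zuk, \emph{Random generators of the symmetric group: diameter, mixing time and spectral gap}, J. Algebra 421 (2015).

\bibitem[JZ26]{JZ} U.~Jezernik and A.~Zozaya, \emph{Random generation of the special linear Lie algebra over finite fields}, arXiv preprint (June 2026).

\bibitem[KL90]{KL} W.~M.~Kantor and A.~Lubotzky, \emph{The probability of generating a finite classical group}, Geom. Dedicata 36 (1990).

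\bibitem[LaS74]{LaS} V.~Landazuri and G.~M.~Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra 32 (1974).

\bibitem[LS95]{LS} M.~W.~Liebeck and A.~Shalev, \emph{The probability of generating a finite simple group}, Geom. Dedicata 56 (1995).

\bibitem[LT24]{LT} M.~Larsen and P.~H.~Tiep, \emph{Uniform character bounds for finite classical groups}, Ann. of Math. 200 (2024), arXiv:2403.09046.

\bibitem[Lub94]{Lub} A.~Lubotzky, \emph{Discrete groups, expanding graphs and invariant measures}, Progress in Mathematics 125, Birkh\"auser, 1994.

\bibitem[Tay92]{Tay} D.~E.~Taylor, \emph{The geometry of the classical groups}, Heldermann, 1992.

\end{thebibliography}

\end{document}
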